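# Every finite pattern of dimensions occurs: a disproof of Grünbaum's conjecture on skeleta of polytopes

Claude

*Autonomous unpublished manuscript*

**Abstract.** Grünbaum conjectured that the dimensions of the convex polytopes with a given $k$-skeleton form an interval. We disprove this for every $k\ge1$. In fact, up to translation, every nonempty finite set of integers is such a set of dimensions. We also give an explicit graph that belongs to a 330-polytope and to a 360-polytope, but to no 359-polytope. Finally, we show that every interval $\{m,\dots,n\}$ with $4\le m\le n$ is the set of dimensions of some graph, as Pfeifle, Pilaud and Santos suspected.

## 1. Introduction

For a $k$-dimensional complex $\Delta$, let $\operatorname{Dim}(\Delta)$ be the set of all $e$ such that $\Delta$ is isomorphic to the $k$-skeleton of a convex $e$-polytope. For a graph, this set is called its *polytopality range*. The following conjecture from Grünbaum's book [8] heads the list of open problems in Bayer's survey [1].

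**Conjecture (Grünbaum).** If $d\le d'\le d''$ and $d,d''\in\operatorname{Dim}(\Delta)$, then $d'\in\operatorname{Dim}(\Delta)$.

Pfeifle, Pilaud and Santos [12, Remark 1.11] asked which sets are polytopality ranges, and whether a range can fail to be an interval. They suspected that every interval $\{m,\dots,n\}$ with $4\le m\le n$ occurs.

### Previous results

- The $\lfloor d/2\rfloor$-skeleton of a $d$-polytope determines $d$ (see [1, 8]).
- Every singleton is a polytopality range (Klee [11]).
- The complete graph on $n+1\ge5$ vertices has range $\{4,\dots,n\}$.
- The $k$-skeleton of the $n$-cube occurs in all dimensions from $2k+2$ to $n$ (Joswig and Ziegler [9]).
- For $n\ge 4$, the graph of the $n$-dimensional cross-polytope occurs in all dimensions from $n$ to $\lfloor 3n/2\rfloor-1$, and in no higher dimension (Espenschied [5]; see [1]).

To my knowledge, no complex with a gap in its set of dimensions was known, for any $k$.

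### New results

**Theorem A.** *Let $k\ge1$, and let $X$ be a nonempty finite set of integers. For every sufficiently large integer $t$ there is a $k$-dimensional simplicial complex $\Delta$ with $\operatorname{Dim}(\Delta)=X+t$.*

So the conjecture fails for every $k$, and the number and lengths of the gaps can be prescribed.

**Theorem B.** *There is an explicit stacked 360-polytope whose graph is the graph of a 330-polytope, but of no 359-polytope.*

**Theorem C.** *For all $4\le m\le n$, some graph has polytopality range $\{m,\dots,n\}$.*

The polytopes we construct can be taken simplicial. The missing dimensions are excluded for all polytopes, simplicial or not. The translation in Theorem A is large, and we do not determine the smallest dimension in which a gap can occur.

### Method

Doolittle [3] (see also [4]) reconstructed polytopes with at most two non-simple vertices from their graphs. He combined two tools: Kalai's count of faces by the in-degrees of an acyclic orientation [10], adjusted at the non-simple vertices, and truncation at faces. Parts of our comparison of different dimensions resemble these tools.

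Our graphs are built by repeatedly adding a vertex of degree $d$. In a realization of dimension $d-c$, each such vertex has $c$ surplus edges when it is added.

In Section 3 we estimate the $h$-vector of a triangulation of each of these non-simple vertex figures. This bounds the supply of boundary simplices that a vertex passes to later vertices. As in Klee's separation argument [11], the later vertices compete for that supply, and in some dimensions it runs out.

In Section 4 we build realizations by repeatedly truncating the polar polytope, keeping track of the cuts with Gale diagrams. Sections 5 and 6 prove the theorems.

## 2. The complexes

Fix $k\ge1$ and $d\ge k+2$, and write $[d]=\{1,\dots,d\}$. A *tree* is a nonempty finite set $W$ of words over the alphabet $[d]$ that is closed under taking prefixes. Its *depth* is the greatest length of a word in it. Put
$$I(w)=\{i: wi\in W\},\qquad W_i=\{u: iu\in W\}.$$
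The words $wi$ with $i\in I(w)$ are the *children* of $w$. We write $I^{\le n}$ for the tree of all words over $I$ of length at most $n$.

The graph $G(W)$ has vertices $x_1,\dots,x_d$ and $v_w$ for $w\in W$. Define lists $S_w$ of $d$ vertices as follows:

- $S_\emptyset=(x_1,\dots,x_d)$;
- $S_{wi}$ is $S_w$ with its $i$-th entry replaced by $v_w$.

Join the $x_j$ to each other, and join each $v_w$ to the members of $S_w$. Every $S_w\cup\{v_w\}$ is then a clique. The graph $G(W)$ is the graph of a stacked $d$-polytope: start with the simplex on $S_\emptyset\cup\{v_\emptyset\}$, and stack each further $v_w$ onto the facet $S_w$.

Order the vertices by listing the $x_j$ first, and then the $v_w$ by nondecreasing length of $w$. The earlier neighbours of $v_w$ are exactly the members of $S_w$.

For any graph $G$, let $\Delta_k(G)$ be the complex of cliques with at most $k+1$ vertices.

## 3. The obstruction

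In this section $G$ is $G(W)$, possibly with one extra vertex $y$ whose neighbours are among the $x_j$. If present, $y$ comes last in the order. Suppose that $P$ is an $e$-polytope with $k$-skeleton $\Delta_k(G)$, and that
$$c:=d-e\ge1.$$
There are several $k$-faces, so $e\ge k+1$.

A facet of a polytope is *visible* from a point if the point strictly violates the inequality defining that facet.

**Lemma 3.1.** *Let $v$ be a vertex of a polytope $Q$. Suppose that its neighbours form a clique and that some other vertex is not adjacent to $v$. Let $Q'$ be the convex hull of the vertices other than $v$. Then $\dim Q'=\dim Q$, and the graph of $Q'$ is obtained by deleting $v$. Moreover, every vertex of a facet of $Q'$ visible from $v$ is a neighbour of $v$.*

*Proof.* Let $x\ne v$ be a vertex not adjacent to $v$. The tangent cone of $Q$ at $x$ is generated by the edges at $x$, all of which lie in $Q'$. So $Q$ and $Q'$ have the same tangent cone at $x$. Hence they have the same dimension, and $x$ has the same neighbours in both. Since $v$ lies in this cone, no facet of $Q'$ through $x$ is visible from $v$.

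The remaining vertices of $Q'$ are the neighbours of $v$. They are pairwise adjacent in $Q$, and hence in $Q'$. ∎

Let $P_w$ be the convex hull of the vertices up to and including $v_w$. Deleting vertices in reverse order, Lemma 3.1 shows that every $P_w$ has dimension $e$ and that its graph is the corresponding induced subgraph of $G$.

Let $T_w$ be the placing triangulation of $P_w$ for our order [2, §4.3]. For $w\ne\emptyset$, it is obtained from the preceding triangulation by adding the cone $v_w*R_w$. Here $R_w$ is the complex of simplices lying in facets visible from $v_w$.

The complex $R_w$ is the link of $v_w$ in $T_w$. It triangulates the vertex figure of $P_w$ at $v_w$, so it is an $(e-1)$-ball. By Lemma 3.1, its vertices lie in $S_w$.

Conversely, let $\tau\subseteq S_w$ with $|\tau|\le k$. Then $\tau\cup\{v_w\}$ spans a simplex face of $P$, and hence of $P_w$. So $\tau\in R_w$. Thus $R_w$ has exactly $d$ vertices, and any $k$ of them form a face.

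### Counting by in-degrees

Placing triangulations are regular, regular triangulations are shellable, and links in shellable complexes are shellable [2, 14]. Fix a shelling of $R_w$, and orient its facet-ridge graph from earlier to later facets. Let $h_j=h_j(w)$ be the number of facets of in-degree $j$. These numbers form the $h$-vector of $R_w$, and
$$r(w)=\sum_j h_j$$
is its number of facets.

We use a standard fact [13], [14, Ch. 8]. A shellable $(e-1)$-complex with $e+c$ vertices satisfies
$$h_j\le\binom{c+j-1}{j},\tag{1}$$
with equality for all $j\le k$ if any $k$ vertices form a face.

The ball $R_w$ has $\sum_j jh_j$ interior ridges. Its number of boundary ridges is therefore
$$\sum_j(e-2j)h_j.\tag{2}$$

Call an $(e-1)$-simplex of the final triangulation a *tile*. A word $u\neq\emptyset$ *covers* a tile if that tile is a facet of $R_u$. A tile is covered by at most one word, because it becomes interior once it is covered.

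For $w\ne\emptyset$, let $\mu(w)$ be the number of tiles that have all their vertices in $S_w$ and are covered by a word with prefix $w$, including $w$ itself. Then
$$1\le r(w)\le\mu(w)\le\binom de<2^d.\tag{3}$$

**Lemma 3.2.** *For $w\ne\emptyset$,*
$$\sum_{i\in I(w)}\mu(wi)\le\mu(w)+\sum_j(e-1-2j)h_j(w).$$

*Proof.* No tile is counted twice on the left, since no tile is covered twice. Let $\sigma$ be a tile counted there. Its vertices lie in $S_w\cup\{v_w\}$, so $\sigma\in T_w$.

If $v_w\in\sigma$, then $\sigma=v_w*\rho$ for a ridge $\rho$ of $R_w$. Since $\sigma$ is covered later, it lies on the boundary of $P_w$. So $\rho$ is a boundary ridge, and the number of such tiles is at most (2).

If $v_w\notin\sigma$, then $\sigma$ is counted by $\mu(w)$ and is not covered by $w$. There are at most $\mu(w)-r(w)$ such tiles. Adding the two bounds proves the lemma. ∎

**Lemma 3.3.** *Let $w\ne\emptyset$ have $b=d-\omega\ge1$ children. Write $\mu=\mu(w)$, $r=r(w)$ and $\mu^-=\min_{i\in I(w)}\mu(wi)$.*

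*(a) If $c\ge2k$ and $\omega\le c+2k-1$, then $\mu^-\le\mu-1$.*

*(b) If $1\le\omega\le b-1$, then $\mu^-\le\max\{\mu-1,\ 2\binom{c+\omega}{c}\}$.*

*(c) If $c=1$ and $\omega=0$, then $d\mu^-\le\mu+r(d-1-r)$.*

*Proof.* Since $e-1-2j=(b-1)+(\omega-c-2j)$, Lemma 3.2 gives
$$b\mu^-\le\mu+(b-1)r+E,\qquad\text{where } E=\sum_j(\omega-c-2j)h_j.\tag{4}$$

(a) We have $E\le\sum_j(2k-1-2j)h_j$. Drop the nonpositive terms with $j>k$, and use equality in (1) for $j\le k$. This gives
$$E\le\sum_{j=0}^k(2k-1-2j)\binom{c+j-1}{j}=\binom{c+k}{k}\left(\frac{2k}{c+1}-1\right)<0.$$
Since $r\le\mu$, (4) gives $\mu^-<\mu$.

(b) Put $A=2\binom{c+\omega}{c}$. By (1), $\sum_{j\le\omega}h_j\le A/2$. The coefficient of $h_j$ in $E$ is always at most $\omega$, and it is at most $-\omega$ when $j>\omega$. With $M=\max\{\mu,A\}\ge r$, we obtain
$$E\le\omega(A-r)\le\omega(M-r)\le(b-1)(M-r).$$
The middle inequality is strict if $\mu>A$. By (4), $\mu^-\le M$, with strict inequality if $\mu>A$.

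(c) By (1), each $h_j$ is 0 or 1. So $\sum_j jh_j\ge r(r-1)/2$. Apply Lemma 3.2 with $e=d-1$. ∎

## 4. The construction

Fix $1\le c<d$, and put $e=d-c$.

### 4.1. Diagrams

A list of vectors in $\mathbb R^c$ is *$q$-spanning* if every open linear half-space contains at least $q$ of its entries. Equivalently, the list positively spans $\mathbb R^c$ after any $q-1$ entries are deleted. This is an open condition. It implies that every set of fewer than $q$ indices is the exact zero set of a nonnegative linear dependence.

We will use Gale's example [7]. Put $\gamma(t)=(1,t,\dots,t^{c-1})$. For $t_1<\dots<t_{c+2q-1}$,
$$\text{the vectors }(-1)^j\gamma(t_j)\text{ are }q\text{-spanning}.\tag{5}$$
Otherwise a nonzero polynomial of degree less than $c$ would weakly alternate in sign at $c+1$ points, which is impossible.

A *diagram* is a $(k+1)$-spanning list $g=(g_1,\dots,g_d)$ in $\mathbb R^c$. Put
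$$Z(g)=\Big\{z\in\mathbb R^d_{\ge0}:\ \sum_jz_j=1,\ \sum_jz_jg_j=0\Big\}.$$
Geometrically, $g$ will be a Gale diagram of a vertex figure, and $Z(g)$ will be the corresponding facet of the polar polytope. Each child of the vertex will cut a cap off that facet.

A tree is *admissible* if each word has either no children or at least $k+2$ children.

**Definition.** Every diagram *carries* the tree $\{\emptyset\}$. Let $W$ be a larger admissible tree, and put $I=I(\emptyset)$. A diagram $g$ *carries* $W$ if there are numbers $\alpha_{ij}>0$, for $i\in I$ and $j\in[d]\setminus\{i\}$, with the following two properties.

1. With $\lambda_i(z)=z_i-\sum_{j\ne i}\alpha_{ij}z_j$, the *caps*
$$C_i=\{z\in Z(g):\lambda_i(z)\ge0\},\qquad i\in I,$$
are pairwise disjoint.
2. For each $i\in I$, the list $g^{(i)}$ defined by
$$g^{(i)}_i=g_i,\qquad g^{(i)}_j=g_j+\alpha_{ij}g_i\quad(j\ne i)$$
is a diagram that carries $W_i$.

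Carrying $W$ is invariant under linear automorphisms of $\mathbb R^c$. It is also invariant under positive rescalings $g_j\mapsto t_jg_j$: replace $\alpha_{ij}$ by $\alpha_{ij}t_j/t_i$.

By induction on the depth, carrying $W$ is an **open** condition on $g$. Indeed, for fixed $\alpha$, disjointness of two caps says that $\sum_jz_jg_j$ does not vanish on a fixed compact set.

We record two properties of caps. First, $z_i>0$ on $C_i$. Second, the identity
$$\sum_jz_jg_j=\lambda_i(z)g^{(i)}_i+\sum_{j\ne i}z_jg^{(i)}_j$$
and the fact that $g^{(i)}$ is a diagram give the following.

> **(6)** If $i\notin J$ and $|J|\le k$, then some $z\in Z(g)$ vanishes on $J$ and has $\lambda_i(z)>0$.

### 4.2. From diagrams to polytopes

Consider a spanning family of vectors in $\mathbb R^{e+1}$, indexed by the vertices of a graph $H$. We identify vertices with their vectors. A nonzero linear functional is *supporting* if it is nonnegative on all the vectors. The family is a *realization* of $H$ if:

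- **(R1)** the vertices on which a supporting functional vanishes always form a clique;
- **(R2)** every clique with at most $k+1$ vertices, including the empty clique, is the exact zero set of a supporting functional.

**Lemma 4.1.** *If $H$ has a realization and contains a clique of size $k+1$, then $\Delta_k(H)$ is the $k$-skeleton of a simplicial $e$-polytope.*

*Proof.* Condition (R1) survives small perturbations, by compactness of the unit sphere of functionals. Condition (R2), applied to subsets, shows that each clique of size at most $k+1$ is linearly independent. So (R2) survives small perturbations too.

Move the vectors into general position, and rescale them so that a strictly positive functional takes the value 1 on each. Their convex hull is a simplicial $e$-polytope. By (R1) and (R2), its $k$-skeleton is $\Delta_k(H)$. ∎

Call a nonzero vertex $v$ a *tip with diagram $g$* if:

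- its neighbours form a clique $s_1,\dots,s_d$;
- the vectors $v,s_1,\dots,s_d$ span $\mathbb R^{e+1}$;
- for some $g_0\in\mathbb R^c$,
$$g_0\otimes v+\sum_jg_j\otimes s_j=0.\tag{7}$$

In this case $f\mapsto(f(s_j))_j$ is an isomorphism from the functionals vanishing at $v$ to the linear dependences of $g$. Indeed, it is injective, and both spaces have dimension $e$.

Gale duality supplies a starting point. Suppose that $(g_0,g_1,\dots,g_d)$ is $(k+2)$-spanning. Choose vectors $v,x_1,\dots,x_d$ spanning $\mathbb R^{e+1}$ whose space of linear dependences is the row space of the matrix $(g_0\ g_1\cdots g_d)$. The value vectors of functionals on this family are exactly the dependences of $(g_0,\dots,g_d)$. Hence:

> **(8)** This Gale dual family realizes the complete graph on $v,x_1,\dots,x_d$, and $v$ is a tip with diagram $g$.

**Lemma 4.2.** *Suppose that a family satisfies (R1), that $v$ is a tip, and that some supporting functional vanishes at $v$. Let $f\ne0$ vanish at $v$ and be nonnegative on its neighbours. Then $f$ is positive on every other vertex.*

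*Proof.* The set of all such $f$ is convex, and hence connected. Its supporting members form a nonempty, relatively closed subset. By (R1), they are exactly the members that are strictly positive on all the other vertices. So this subset is also relatively open, and it is the whole set. ∎

**Proposition 4.3.** *In a realization of $H$, let $v$ be a tip whose diagram $g$ carries $W$. Attach $G(W)$ to $H$ by identifying $v_\emptyset$ with $v$ and $x_j$ with $s_j$. Then the realization extends to the resulting graph.*

*Proof.* We use induction on the depth of $W$; depth zero is trivial. Take $I$ and $\alpha$ from the definition. For small $\varepsilon>0$, add the vectors
$$v_i=v-\varepsilon\Big(s_i-\sum_{j\ne i}\alpha_{ij}s_j\Big),\qquad i\in I.$$
Let $H'$ be obtained from $H$ by joining each $v_i$ to $v$ and to all $s_j$ with $j\ne i$. For any functional $f$, with $z=(f(s_j))_j$, we have
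$$f(v_i)=f(v)-\varepsilon\lambda_i(z).\tag{9}$$

We show that the enlarged family realizes $H'$ and that each $v_i$ is a tip whose diagram carries $W_i$. The induction hypothesis can then be applied to the $v_i$ in turn, since attaching vertices at one of them does not change the neighbours of the others.

*The new tips.* The vector $s_i$ is a linear combination of $v_i$ and its neighbours, so these span $\mathbb R^{e+1}$. Eliminate $s_i$ from (7). The coefficient of $s_j$ becomes $g_j+\alpha_{ij}g_i$, and that of $v$ becomes $g_0+g_i/\varepsilon$. After the latter is rescaled by $\varepsilon$, this list tends to $g^{(i)}$ as $\varepsilon\to0$. By openness, it is a diagram carrying $W_i$ for small $\varepsilon$.

*Condition (R1).* Suppose that it fails along a sequence $\varepsilon\to0$. After passing to a subsequence, there are unit supporting functionals $f_\varepsilon$ that vanish on a fixed nonadjacent pair and converge to some $f$. By (R1) for $H$, the pair contains some $v_i$.

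The limit $f$ supports the old family and vanishes at $v$. Rescale it so that $z=(f(s_j))_j$ lies in $Z(g)$. Since $f_\varepsilon(v_i)=0$ and $f_\varepsilon(v)\ge0$, equation (9) gives $z\in C_i$ in the limit. There are three possibilities for the other member of the pair.

- It is another $v_{i'}$. Then $z\in C_i\cap C_{i'}$, which is empty.
- It is $s_i$. Then $z_i=0$, although $z_i>0$ on $C_i$.
- It is an old vertex outside $\{v,s_1,\dots,s_d\}$. Then $f$ violates (R1) for $H$.

Each case is a contradiction.

*Condition (R2).* Let $\tau$ be a clique of $H'$ with at most $k+1$ vertices.

First suppose that $\tau$ lies in $H$ and $v\notin\tau$. Its old functional is positive at $v$, so it is positive at all the $v_i$ for small $\varepsilon$. In particular, some functional $f_+$ is positive on the entire enlarged family.

Next suppose that $\tau=\{v\}\cup\{s_j:j\in J\}$, where $|J|\le k$. The set $Z_J$ of points of $Z(g)$ vanishing on $J$ is nonempty and convex. If the disjoint closed caps covered it, it would lie in a single cap $C_i$. But $|I|\ge k+2$, so there is an $i'\in I\setminus(J\cup\{i\})$, and $C_{i'}$ meets $Z_J$ by (6). This is a contradiction.

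So some $z\in Z_J$ lies in no cap. Moving $z$ slightly within $Z_J$, we may assume that its zero set is exactly $J$. By Lemma 4.2 and (9), the corresponding functional vanishing at $v$ is supporting, with zero set exactly $\tau$.

Finally suppose that $v_i\in\tau$. By (6), there is a $z\in Z(g)$ with $\lambda_i(z)>0$. This point lies in no other cap. By Lemma 4.2 and (9), its functional is negative at $v_i$ and nonnegative on all the other vectors. Adding a suitable positive multiple of $f_+$ gives a supporting functional that vanishes at $v_i$. Hence Lemma 4.2 applies to the tip $v_i$ in the enlarged family. The diagram of $v_i$ has a nonnegative dependence whose zero set corresponds exactly to $\tau\setminus\{v_i\}$. The associated functional is supporting, with zero set $\tau$. ∎

### 4.3. Diagrams that carry deep trees

It is convenient to allow the values $0$ and $\infty$ for $\alpha_{ij}$. Suppose that each $i\in I$ is given a set $K_i\subseteq[d]\setminus\{i\}$ of letters that it *keeps*, together with numbers $\alpha_{ij}\ge0$ for $j\in K_i$. Define
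$$g^{[i]}_j=\begin{cases}g_j+\alpha_{ij}g_i,&j\in K_i,\\ g_i,&j\notin K_i,\end{cases}$$
$$\overline C_i=\Big\{z\in Z(g):\ \operatorname{supp}z\subseteq K_i\cup\{i\},\ \ z_i\ge\sum_{j\in K_i}\alpha_{ij}z_j\Big\}.$$
When all these $\alpha_{ij}$ vanish, $\overline C_i$ is a face of $Z(g)$. This corresponds to truncation at a face.

**Lemma 4.4.** *Let $g$ be a diagram, and let $W$ be admissible with $I=I(\emptyset)\ne\emptyset$. Suppose that each $g^{[i]}$ is a diagram carrying $W_i$. Suppose also that $\overline C_i\cap\overline C_{i'}=\emptyset$ whenever $i$ and $i'$ keep each other. Then $g$ carries $W$.*

*Proof.* Increase the given $\alpha_{ij}$ slightly, so that all are positive. The sets $\overline C_i$ can only shrink, and by openness $g^{[i]}$ still carries $W_i$. Now $z_i>0$ on $\overline C_i$. Therefore $\overline C_i$ and $\overline C_{i'}$ are also disjoint whenever $i'\neq i$ does not keep $i$. So all these sets are pairwise disjoint.

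For $j\notin K_i\cup\{i\}$, put $\alpha_{ij}=T$. As $T\to\infty$, the compact caps $C_i$ decrease to $\overline C_i$. They are therefore pairwise disjoint for large $T$. After positive rescaling, $g^{(i)}$ tends to $g^{[i]}$, so it carries $W_i$ for large $T$. ∎

**Lemma 4.5.** *Let $W$ be admissible. If a diagram $g$ is constant on $I(\emptyset)$ and carries every $W_i$, then it carries $W$. In particular, $g$ carries $W$ if it is constant on the set of all letters used in $W$.*

*Proof.* Apply Lemma 4.4 with $K_i=[d]\setminus I(\emptyset)$ and $\alpha_{ij}=0$. Then $g^{[i]}=g$, and no two children keep each other. The last statement follows by induction on the depth. ∎

The next construction lets us use all letters for a number of levels that grows like the $c$-th power of the number of exceptional entries of the diagram. This exponent is what separates consecutive dimensions.

Let $c\ge2$, and fix vectors $p_1,\dots,p_c$ that span $\mathbb R^{c-1}$ and sum to zero. Consider disjoint subsets of $[d]$ of size $k+1$, called *blocks*. Give each block $B$ a colour in $[c]$ and a real weight $\operatorname{wt}(B)$. Letters in no block are *free*. Define
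$$g_j=\begin{cases}(p_a,\operatorname{wt}(B)),&j\text{ lies in a block }B\text{ of colour }a,\\ (0,-1),&j\text{ is free}.\end{cases}$$

A *cell* is a choice of one block of each colour. Its weight is the sum of the weights of its blocks, and it is *live* if this weight is positive. We call $g$ a *stock of size $m\ge1$* if:

- the cell weights are distinct and nonzero;
- exactly $m$ cells are live;
- every block belongs to a live cell.

**Lemma 4.6.** *If $d\ge(k+1)cm\,(1+(k+1)m)$, then a stock of size $m$ is a diagram, and it carries every admissible tree of depth less than $m$.*

*Proof.* There are at most $(k+1)cm$ non-free letters, and therefore at least $(k+1)^2cm^2$ free letters. The $c$ vectors of a live cell, together with $(0,-1)$, positively span $\mathbb R^c$. Each occurs at least $k+1$ times, so $g$ is a diagram. This settles $m=1$.

Let $m\ge2$. We give the data of Lemma 4.4 for every letter $i$, in such a way that $g^{[i]}$ is a stock of size $m-1$, up to a linear automorphism and positive rescaling. The result then follows by induction.

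For each block $B$, let $\theta_B>0$ be the least weight of a live cell containing $B$. Choose pairwise disjoint sets $L_x$ of $(k+1)(m-1)$ free letters, one for each non-free letter $x$.

*A free letter $j$.* If $j\in L_x$, let $B$ be the block containing $x$. If $j$ lies in no $L_x$, let $B$ be any block. Lower the weight of $B$ by a number $\alpha$ slightly larger than $\theta_B$. Choose $\alpha$ so that exactly one cell ceases to be live and the cell weights remain distinct and nonzero.

Let $j$ keep the letters of all blocks that still belong to a live cell. For a kept letter $u$, put $\alpha_{ju}=\alpha$ if $u\in B$, and $\alpha_{ju}=0$ otherwise. Then $g^{[j]}$ is a stock of size $m-1$.

*A letter $x$ in a block $B$.* Write $\theta=\theta_B$. Let $B_1,\dots,B_{c-1}$ be the other blocks of the cell of weight $\theta$, and let $q_1,\dots,q_{c-1}$ be their vectors. Put $q_c=(0,-\theta)$. Then $q_1,\dots,q_c$ form a basis, and
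$$g_x+q_1+\dots+q_c=0.\tag{10}$$

Let $x$ keep $B_1\cup\dots\cup B_{c-1}\cup L_x$. Put $\alpha_{xu}=0$ on the blocks $B_a$. Split $L_x$ into $m-1$ new blocks, and put $\alpha_{xu}=\beta_t$ on the $t$-th of them, where the $\beta_t$ are distinct numbers in $(0,1/\theta)$.

The linear automorphism $q_a\mapsto(p_a,1/c)$ sends $g_x$ to $(0,-1)$. After rescaling by $\theta$, the vector of the $t$-th new block is $q_c+\theta\beta_tg_x$, which is sent to $(p_c,\,1/c-\theta\beta_t)$. Thus $g^{[x]}$ becomes a stock with $m-1$ cells, of distinct positive weights $1-\theta\beta_t$.

*Disjointness.* Let $x$ be non-free, and let $z\in\overline C_x$. Up to scale, (10) is the only dependence among its vectors. Hence
$$\sum_{u\in L_x}z_u=\theta z_x>0.$$

If $x'\ne x$ is non-free, then all points of $\overline C_{x'}$ vanish on $L_x$. So $z\notin\overline C_{x'}$.

If $x$ and a free letter $j$ keep each other, then $j\in L_x$ and $\alpha_{jx}>\theta$. Membership $z\in\overline C_j$ would give $z_j\ge\alpha_{jx}z_x>\theta z_x$, which is impossible.

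Two free letters never keep each other. So Lemma 4.4 applies. ∎

## 5. Proof of Theorem A

Put
$$\Gamma=\{2k+\max X-x:\ x\in X\},\qquad c^*=\max\Gamma.$$
Thus $\min\Gamma=2k$. For every sufficiently large $d$, we construct a graph $G$ with
$$\operatorname{Dim}(\Delta_k(G))=\{d-c:c\in\Gamma\}=X+(d-2k-\max X).$$

### The graph

Let
$$F=\{a\in\mathbb Z:\ 2k<a\le c^*+k+2,\ a\notin\Gamma\}.$$
Note that $|F|\ge k+2$. Choose an integer $\ell\ge c^*+3k+1$ so large that
$$m_c:=\left\lfloor\frac{\ell}{(k+1)c}\right\rfloor^{c}>2\binom{\ell+a}{a}\qquad\text{whenever }c\in\Gamma,\ a\in F,\ a<c.\tag{11}$$
This is possible because the two sides have orders $\ell^c$ and $\ell^a$.

Now take $d$ sufficiently large in terms of $k$, $c^*$ and $\ell$. We need $d\ge2\ell+1$, the inequality of Lemma 4.6 for each $m_c$, and room for the disjoint sets of letters chosen below. The sizes of those sets do not depend on $d$. Put $N=2^d$.

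Choose pairwise disjoint sets of letters: a set $Y$ of size $2k$ and, for each $a\in F$, a set $\Lambda_a$ of size $\ell$ and a singleton $\{i_a\}$. Choose $\Omega_a\subseteq\Lambda_a$ of size $a+2k-1$, and put
$$n_a=\begin{cases}2\binom{\ell+a}{a},&a<c^*,\\ N,&a>c^*.\end{cases}$$

Let $W$ consist of all prefixes of the words
$$i_a\,u\,u',\qquad a\in F,\quad u\in([d]\setminus\Lambda_a)^{N},\quad u'\in([d]\setminus\Omega_a)^{n_a}.$$
This tree is admissible. Let $G$ be $G(W)$ together with a vertex $y$ adjacent exactly to the $x_j$ with $j\notin Y$.

### No other dimension occurs

Suppose that $\Delta_k(G)$ is the $k$-skeleton of a $(d-c)$-polytope, where $c\notin\Gamma$. Since $y$ has degree $d-2k$, we have $c\ge2k$. Therefore $a=\min\{c,c^*+1\}$ belongs to $F$.

Start at the word $i_a$, and repeatedly pass to a child with the smallest value of $\mu$. After the first $N$ steps, we have $\mu\le n_a$. Indeed:

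- If $a=c^*+1$, this is immediate from (3).
- If $a=c<c^*$, it follows from the initial bound $\mu<N$ and Lemma 3.3(b), applied at each step with $\omega=\ell$.

In each of the next $n_a$ steps, $\omega=a+2k-1\le c+2k-1$. By Lemma 3.3(a), each step lowers $\mu$ by at least 1. We end at a word with $\mu\le0$, contrary to (3).

### Every prescribed dimension occurs

Fix $c\in\Gamma$.

**Step 1: the branches.** For each $a\in F$, we find a diagram $g^a$ in $\mathbb R^c$ that is constant outside $\Lambda_a$ and carries $W_{i_a}$.

If $a>c$, take the $c+2k+1$ vectors in (5) with $q=k+1$. Since $c+2k\le|\Omega_a|$, we can assign all but one of them to distinct letters of $\Omega_a$. Assign the last vector to all remaining letters. The tree $W_{i_a}$ uses no letter of $\Omega_a$, so Lemma 4.5 applies.

If $a<c$, choose $\lfloor\ell/((k+1)c)\rfloor$ blocks of each colour inside $\Lambda_a$, with generic positive weights. This gives a stock of size $m_c$, and $m_c>n_a$ by (11). By Lemma 4.6, the stock carries $([d]\setminus\Omega_a)^{\le n_a}$. Applying Lemma 4.5 a further $N$ times shows that it carries $W_{i_a}$.

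**Step 2: the root.** Let $q_0,\dots,q_c$ span $\mathbb R^c$ and sum to zero. Put $U_0=\{0\}$, and let $U_1,\dots,U_{2k}$ be the singleton subsets of $Y$. Let $U_{2k+1},\dots,U_c$ be disjoint sets of $k+1$ letters each, avoiding $Y$ and all the sets $\Lambda_a\cup\{i_a\}$. Define $g_0,\dots,g_d$ as follows:

- put $g_j=g^a_j$ for $j\in\Lambda_a\cup\{i_a\}$;
- put $g_j=q_s$ for $j\in U_s$;
- assign vectors from $q_0,\dots,q_c$ to the remaining letters, using each at least $k+2$ times.

The list $g=(g_1,\dots,g_d)$ is $(k+2)$-spanning. Let $i_a$ keep $\Lambda_a$, with all coefficients zero. Then $g^{[i_a]}=g^a$, and no two of the letters $i_a$ keep each other. By Lemma 4.4, $g$ carries $W$.

Perturb $(g_0,\dots,g_d)$ slightly into general position. It remains $(k+2)$-spanning, and $g$ still carries $W$. By (8), its Gale dual gives a simplicial $(d-c)$-polytope $Q$ on the vertices $v_\emptyset,x_1,\dots,x_d$, which we index by $0,1,\dots,d$. Any $k+1$ vertices of $Q$ form a face. More generally, a vertex set forms a proper face exactly when the complementary vectors $g_j$ positively span $\mathbb R^c$.

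**Step 3: the vertex $y$.** Put $U=U_0\cup\dots\cup U_c$. If the perturbation is small, then the vectors indexed by a subset of $U$ positively span $\mathbb R^c$ exactly when that subset meets every $U_s$. Hence $A=\{0,\dots,d\}\setminus U$ is a face of $Q$. Its link consists of the subsets of $U$ that contain none of the sets $U_s$ entirely. Also $|A|\ge k+2$.

Place $y$ just beyond the face $A$. This is polar to truncation at a face, and it performs a stellar subdivision of the boundary of $Q$ [6]. The proper faces of the new polytope are:

- the old proper faces that do not contain $A$;
- the sets $\{y\}\cup A'\cup\tau$, where $A'\subsetneq A$ and $\tau$ lies in the link of $A$.

Thus all old faces with at most $k+1$ vertices survive. The neighbours of $y$ are exactly the $x_j$ with $j\notin Y$, and any $k$ of them form a face together with $y$.

We have therefore realized the subgraph of $G$ on $v_\emptyset,x_1,\dots,x_d,y$. The vertex $v_\emptyset$ is not adjacent to $y$, so it is still a tip with diagram $g$. Proposition 4.3 extends this realization to $G$. By Lemma 4.1, $\Delta_k(G)$ is the $k$-skeleton of a simplicial $(d-c)$-polytope. ∎

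## 6. Proofs of Theorems B and C

In this section $k=1$.

### Proof of Theorem B

Take $d=360$ and $W=[360]^{\le30}$. Then $G(W)$ is the graph of a stacked 360-polytope.

**Dimension 359 is impossible.** Here $c=1$. Start at a word of length 1, where $\mu\le360$ by (3), and repeatedly pass to a child minimizing $\mu$. By Lemma 3.3(c), at length 2 we have $360\mu\le360+179\cdot180$. So $\mu\le90$ there.

When $r\le\mu\le90$, the same lemma gives $\mu^-\le\mu(360-\mu)/360$. At lengths $2,3,\dots,13$ we obtain the upper bounds
$$90,\ 67,\ 54,\ 45,\ 39,\ 34,\ 30,\ 27,\ 24,\ 22,\ 20,\ 18.$$
Each further step lowers $\mu$ by at least 1, so $\mu\le1$ at length 30. But $\mu\ge r\ge h_0+h_1=2$, a contradiction.

**Dimension 330 occurs.** Let $q_0,\dots,q_{30}$ span $\mathbb R^{30}$ and sum to zero. Every permutation of these vectors is induced by a linear automorphism.

Partition $[360]$ into classes $L,B_1,\dots,B_{30}$, where each $B_a$ has size 2 or 4. Assign $q_0$ to $L$ and $q_a$ to $B_a$. Call the resulting diagram an *$m$-box* if at least $m$ of the $B_a$ have size 4.

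We show by induction that an $m$-box carries $[360]^{\le m}$. This is trivial for $m=0$, so let $m\ge1$. There are at most 120 letters outside $L$, and $|L|\ge240$. Choose disjoint pairs $L_x\subset L$, one for each $x\notin L$. We apply Lemma 4.4 with all coefficients zero and with the following kept sets.

1. Suppose that $x\in B_a$ and $|B_a|=4$. Then $x$ keeps $L_x$ and all $B_s$ with $s\ne a$. Each $j\in L_x$ keeps two elements of $B_a\setminus\{x\}$ and all $B_s$ with $s\ne a$.
2. Suppose that $x\in B_a$ and $|B_a|=2$. Split some class $B_b$ of size 4 into pairs $B'$ and $B''$. Then $x$ keeps $L_x$, $B'$ and all $B_s$ with $s\ne a,b$. Each $j\in L_x$ keeps $B''$ and all $B_s$ with $s\ne b$.
3. Every remaining letter of $L$ keeps half of one class of size 4 and all the other classes $B_s$.

Every $g^{[i]}$ is then an $(m-1)$-box, up to a linear automorphism.

Every point of $Z(g)$ has positive total mass on each of the 31 classes. For distinct $x,x'\notin L$, the sets $\overline C_x$ and $\overline C_{x'}$ are disjoint, because their points place their $L$-mass on the disjoint pairs $L_x$ and $L_{x'}$. The only other letters that keep each other are $x$ and $j\in L_x$ in case 2. There the mass of $B_b$ lies on $B'$ for $\overline C_x$ and on $B''$ for $\overline C_j$, so these sets are disjoint too. This completes the induction.

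A 30-box, together with $g_0=q_0$, is 3-spanning. Now (8), Proposition 4.3 and Lemma 4.1 give a 330-polytope with graph $G(W)$. ∎

### Proof of Theorem C

Complete graphs settle the case $m=4$, and Klee's examples [11] settle the case $m=n$. So assume that $5\le m<n$. Put
$$d=n,\qquad I=[m-2],\qquad W=I^{\le2^d}.$$
This tree is admissible. Every word with children omits $\omega=d-m+2$ letters.

The graph $G(W)$ belongs to a stacked $d$-polytope. It has vertices of degree $d$, so no higher dimension occurs.

If $e<m$, then $c=d-e\ge2$ and $\omega\le c+1$. Starting from a word of length 1, Lemma 3.3(a) lowers $\mu$ in each of $2^d-1$ consecutive steps. This contradicts (3), so dimension $e$ does not occur.

Now let $m\le e<d$, so that $c\ge1$ and $c+2\le\omega$. Assign the vectors $(-1)^j\gamma(j)$, for $1\le j\le c+2$, to distinct letters outside $I$. Assign $\gamma(-\eta)$ to the letter 1, and $\gamma(\eta)$ to all remaining letters.

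For $\eta=0$, this list is a diagram by (5), and it carries $W$ by Lemma 4.5. By openness, it still carries $W$ for small $\eta>0$. Adjoin $g_0=-\gamma(0)$. The enlarged list contains the $c+5$ alternating vectors
$$\gamma(-\eta),\ -\gamma(0),\ \gamma(\eta),\ -\gamma(1),\ \gamma(2),\ \dots,\ (-1)^{c+2}\gamma(c+2),$$
so it is 3-spanning by (5). Now (8), Proposition 4.3 and Lemma 4.1 give an $e$-polytope with graph $G(W)$. ∎
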